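# Multiples and graded limits of indecomposable modules.

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification.* Primary: 16G60, 16G20. Secondary: 16W50, 16G30.
*Keywords:* Indecomposable module. Brauer-Thrall conjecture. Covering. Lattice. Kronecker module.

> **Abstract.** Let $A$ be a finite-dimensional algebra over an algebraically closed field. We show that the dimension vectors of the indecomposable $A$-modules share three basic properties with the positive roots of a quiver, whatever the global dimension or the representation type of $A$.
>
> If there are infinitely many indecomposable modules with dimension vector $\mathbf d$, then there are infinitely many with dimension vector $m\mathbf d$, for every $m\ge 1$. This sharpens Smalø's inductive step for the second Brauer-Thrall conjecture. If $A$ is graded by a free group, or by any locally indicable group, then every dimension vector of an indecomposable module is that of a gradable indecomposable module. Finally, in each dimension the number of parameters of the indecomposable modules can only go up when the algebra degenerates, also in mixed characteristic.
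>
> The same method shows that every indivisible root of a quiver without oriented cycles is realized by integer matrices which form an indecomposable representation over every field.

## 1. Introduction.

Let $k$ be an algebraically closed field and $A$ a finite-dimensional $k$-algebra. Modules are finite-dimensional, and the *dimension vector* of a module records the multiplicities of its composition factors. We call $\mathbf d$ a *root* of $A$ provided it is the dimension vector of an indecomposable module. The root is *imaginary* provided there are infinitely many isomorphism classes of such modules. For path algebras, these are the positive roots and the positive imaginary roots of the quiver, by Kac's theorem [K1, K2].

Ringel's study [R2] of the graded Kronecker modules is guided by the expectation that gradable modules, rare as they are, reflect the behavior of arbitrary ones. For a quiver, this is true on the level of dimension vectors: every root lifts to the universal cover (see [R1] for the Kronecker quivers and [FW] in general). The general proof rests on the Kac polynomials. So does the classical proof of Kac's theorem, which shows that the roots do not depend on the characteristic and that multiples of imaginary roots are imaginary roots.

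An arbitrary algebra has neither a Weyl group nor Kac polynomials. Nevertheless, all three statements have counterparts for it.

**Theorem 1.** *If $\mathbf d$ is an imaginary root of $A$, then $m\mathbf d$ is an imaginary root of $A$ for every $m\ge 1$.*

Smalø [S] showed that one imaginary root forces infinitely many, but his argument does not say which. Bongartz [Bo], using the structure theory of minimal representation-infinite algebras, showed that a representation-infinite algebra has infinitely many indecomposable modules in all multiples of *some* dimension. For tame algebras, Theorem 1 follows from Crawley-Boevey's theorem on homogeneous tubes [C1]. To our knowledge, it is new for wild algebras.

A group is *locally indicable* provided each of its non-trivial finitely generated subgroups maps onto $\mathbb Z$. Free groups and torsion-free abelian groups are examples.

**Theorem 2.** *Let $A$ be graded by a locally indicable group. Then every root of $A$ is the dimension vector of a gradable indecomposable module.*

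A monomial algebra is graded by the free group on its arrows. Thus its roots are just the push-downs of the roots of its universal cover, whose quiver is a tree. The classical covering theorems [G2, GG, DS] give conditions under which all indecomposable modules are gradable, or describe those which are not. Theorem 2 needs no condition on the cover.

For a natural number $d$, let $p(A,d)$ be the number of parameters of the indecomposable modules of dimension $d$, see (2.1).

**Theorem 3.** *Let $R$ be a discrete valuation ring and $\Lambda$ an $R$-algebra which is finitely generated as an $R$-module. Let $A_0$ and $A_1$ be the special and the generic geometric fibre of $\Lambda$. Then*
$$p(A_0,d)\ge p(A_1,d)\qquad\text{for all } d.$$
*In particular, if $A_1$ has an indecomposable module of dimension $d$, then so has $A_0$.*

The corresponding inequality for all modules, decomposable or not, underlies the theorems of Geiss [Ge] and Crawley-Boevey [C2] on degenerations of wild algebras. That inequality does not keep track of the dimensions in which indecomposable modules occur.

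**Theorem 4.** *Let $Q$ be a quiver without oriented cycles and $\alpha$ an indivisible positive root. There is a representation of $Q$ by integer matrices, with dimension vector $\alpha$, which is indecomposable over every field.*

For real Schur roots, this is due to Crawley-Boevey [C3].

Theorems 2 and 4 are related to Ringel's conjecture that every root of a quiver is the dimension vector of an indecomposable tree module (see [R1]), since tree modules are gradable and are given by integer matrices. We do not prove that conjecture.

Section 2 fixes the notation. All four theorems rest on Proposition 1 in section 3: a reduction of an indecomposable module can always be improved to an indecomposable reduction. Its proof extends an argument of Ribet [Ri]. For simple modules, indecomposable reductions go back to Thompson [T], see also Bellaïche [Be]. Theorem 1 is proved in section 4, Theorem 2 in section 5, and Theorems 3 and 4 in section 6. Section 7 contains examples.

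## 2. Preliminaries.

**(2.1) Module varieties.** We write $\hom(M,N)=\dim\operatorname{Hom}(M,N)$ and $\operatorname{end}(M)=\hom(M,M)$. Let $\operatorname{mod}(A,d)$ be the variety of $A$-module structures on $k^d$. The orbits of $\operatorname{GL}_d$ are the isomorphism classes, and the orbit of $M$ has dimension $d^2-\operatorname{end}(M)$.

The function $\hom$ is upper semicontinuous and the dimension vector is locally constant. The decomposable modules form a constructible set, namely the image of the variety of modules with a non-trivial idempotent endomorphism. Similarly, the pairs of isomorphic modules form a constructible set. These sets are compatible with the passage to a larger algebraically closed field.

Let $I_c\subseteq \operatorname{mod}(A,d)$ be the set of indecomposable modules whose orbit has dimension $c$. The *number of parameters* is
$$p(A,d)=\max_c\,(\dim I_c-c).$$
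It is $-\infty$ if there is no indecomposable module of dimension $d$.

**(2.2) Degenerations.** We write $M\le N$ provided $N$ arises from $M$ in finitely many steps, each of which replaces the middle term $E$ of an exact sequence
$$0\to V\to E\to U\to 0$$
by $U\oplus V$. In this case, $M$ and $N$ have the same dimension vector, and $\hom(X,M)\le\hom(X,N)$ for all $X$. Over an algebraically closed field, $N$ lies in the orbit closure of $M$.

*If the sequence does not split, then $\operatorname{end}(E)<\operatorname{end}(U\oplus V)$.* Indeed, we have
$$\operatorname{end}(E)\le\hom(E,U)+\hom(E,V),\qquad \hom(E,U)\le\hom(U\oplus V,U).$$
Also $\hom(E,V)<\hom(U\oplus V,V)$, because the identity of $V$ does not extend to $E$.

**(2.3) Lattices.** Let $R$ be a discrete valuation ring with uniformizer $s$ and field of fractions $K$, and let $\Lambda$ be an $R$-algebra. A *lattice* is a $\Lambda$-module $L$ which is free of finite rank over $R$. We write $L_K=L\otimes_RK$ and call $\overline L=L/sL$ the *reduction* of $L$. If $\Lambda$ is a finitely generated $R$-module, then every $\Lambda\otimes_R K$-module of finite dimension is of the form $L_K$: take the $\Lambda$-module generated by a basis.

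For lattices $L,L'$, semicontinuity reads
$$\hom(\overline L,\overline{L'})\ge\hom(L_K,L'_K).$$

**(2.4) Field extensions.** We use two standard facts on modules over a finite-dimensional algebra over a field $K$ with algebraic closure $\overline K$. If $M$ is indecomposable, then the indecomposable summands of $M\otimes\overline K$ are conjugate under $\operatorname{Aut}(\overline K/K)$. And two modules which have a common non-zero summand over $\overline K$ have one over $K$ (Noether-Deuring).

**(2.5) Gradings.** Let $A=\bigoplus_{g\in G}A_g$ be graded by a group $G$, and let $X$ be a left $G$-set. An *$X$-graded module* is a module $M=\bigoplus_{x\in X}M_x$ with $A_gM_x\subseteq M_{gx}$. Its *support* is the set of all $x$ with $M_x\ne0$. It is *$X$-indecomposable* provided it is non-zero and not the direct sum of two non-zero $X$-graded submodules. A module is *gradable* provided it admits a $G$-grading.

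The following is well known, compare [G2, GG].

**Lemma 1.** *If $G$ is torsion-free, then every $G$-indecomposable module $M$ is indecomposable.*

Proof. The algebra $E=\operatorname{End}_A(M)$ is the direct sum of the spaces
$$E_g=\{f\in E\mid f(M_x)\subseteq M_{xg}\text{ for all }x\},$$
and $E_1$ is local. For $g\neq1$, the elements of $E_g$ are nilpotent, since the support of $M$ is finite. Hence $E_gE_{g^{-1}}\subseteq\operatorname{rad}E_1$. It follows that $\operatorname{rad}E_1\oplus\bigoplus_{g\neq 1}E_g$ is an ideal of codimension $1$ which is spanned by nilpotent elements. Such an ideal is nilpotent, by a theorem of Wedderburn. Thus $E$ is local. $\square$

## 3. Indecomposable reductions.

**Proposition 1.** *Let $R$ be a complete discrete valuation ring and $\Lambda$ an $R$-algebra. Let $L$ be a lattice such that $L_K$ is indecomposable. Then there is a lattice $L'$ with $L'_K=L_K$ such that $\overline{L'}$ is indecomposable and $\overline{L'}\le\overline L$.*

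Proof. Among the lattices $L'$ with $L'_K=L_K$ and $\overline{L'}\le\overline L$, choose one with $\operatorname{end}(\overline{L'})$ minimal. Assume that $\overline{L'}=U\oplus V$ with non-zero modules $U,V$. Lifting bases of $U$ and $V$, we write the action of $\Lambda$ on $L'$ in block form
$$\rho=\begin{pmatrix}a&b\\ c&d\end{pmatrix},\qquad b\equiv0,\quad c\equiv 0 \pmod s.$$
Here, $a,b,c,d$ are matrix-valued functions on $\Lambda$, and $\overline a,\overline d$ give the actions on $U,V$.

Suppose that $c=s^nc'$ with $n\ge1$ and $c'$ integral. Conjugation by the block diagonal matrix with entries $1$ and $s^{-n}$ turns $\rho$ into
$$\begin{pmatrix}a&s^nb\\ c'&d\end{pmatrix}.$$
This is the action on another lattice in $L_K$. Its reduction $E$ is an extension of $U$ by $V$, thus $E\le\overline{L'}\le\overline L$. By (2.2) and the choice of $L'$, the extension splits. So there is a matrix $h$ over $R$ with
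$$c'\equiv dh-ha\pmod s.$$

Now conjugate $\rho$ by $\begin{pmatrix}1&0\\ s^nh&1\end{pmatrix}$. This does not change $\rho$ modulo $s$. The new lower left block is
$$c+s^n(ha-dh)-s^{2n}hbh,$$
which is divisible by $s^{n+1}$.

We repeat this step for $n=1,2,\dots$. Since $R$ is complete, the base changes converge, and in the limit $c=0$. Thus $L'$ has a submodule $L_U$ which is a direct summand over $R$ and reduces to the submodule $U$ of $\overline{L'}$.

By symmetry, there is such a submodule $L_V$ reducing to $V$. Nakayama's lemma gives $L'=L_U+L_V$, and the sum is direct since the ranks add up. This contradicts the indecomposability of $L_K$. $\square$

Two features of Proposition 1 will be used. First, $L_K$ may decompose over $\overline K$. Second, the inequality $\overline{L'}\le\overline L$ keeps some control over the new reduction.

## 4. Proof of Theorem 1.

Let $\mathbf d$ be an imaginary root of $A$ and $m\ge1$. We let $m$ members of a family of indecomposable modules collide, in such a way that the monodromy permutes them transitively.

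**Lemma 2.** *There is a smooth irreducible affine curve $C$ and an algebraic family $N(t)$, $t\in C$, of indecomposable modules with dimension vector $\mathbf d$, in which every isomorphism class occurs only finitely often.*

Proof. The indecomposable modules with dimension vector $\mathbf d$ form a finite union of irreducible locally closed sets, on each of which the orbit dimension is constant. One of these sets, say $Z$, contains two non-isomorphic modules. Every orbit meets $Z$ in a closed subset, since the orbits in its boundary have smaller dimension. Choose an irreducible curve in $Z$ through two non-isomorphic modules, and let $C$ be a smooth affine open part of it. $\square$

We regard the family as an $A\otimes k[C]$-module $N$ which is free over $k[C]$. Let $h$ be the minimal value of $\hom(N(\tau),N(t))$ on $C\times C$. It is attained on a dense open set. We have
$$\operatorname{end}(N(t))\ge h+1\qquad\text{for all } t\in C. \tag{1}$$
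Otherwise, the homomorphism spaces would form a vector bundle near $(t,t)$. The identity of $N(t)$ would then extend to isomorphisms $N(\tau)\to N(t)$ for all $\tau$ near $t$, contrary to Lemma 2.

Let $\Delta\subseteq C\times C$ be the closure of the set of pairs $(\tau,t)$ with $\tau\ne t$ and $N(\tau)\cong N(t)$. This set is constructible, has dimension at most $1$ and avoids the diagonal. So $\Delta$ meets the diagonal in finitely many points. Therefore all but finitely many points $t_0\in C$ satisfy the following two conditions:

(a) $\hom(N(\tau),N(t_0))=h$ for almost all $\tau\in C$.

(b) $(t_0,t_0)\notin\Delta$.

**Proposition 2.** *Let $t_0$ satisfy* (a) *and* (b). *There is an indecomposable module $M$ with dimension vector $m\mathbf d$ such that*
$$\hom(N(t_0),M)>mh,\qquad \hom(N(\tau),M)\le mh\quad\text{for almost all }\tau\in C.$$

Proof. Let $u\in k[C]$ be a local parameter at $t_0$, so that $k[C]$ embeds into $R'=k[[u]]$. Put
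$$s=u^m+u^{m+1},\qquad R=k[[s]].$$
Then $R'$ is free of rank $m$ over $R$, and $sR'=u^mR'$. Since $ds/du\neq0$ in every characteristic, the field $K'=k((u))$ is separable over $K=k((s))$.

Consider $L=N\otimes_{k[C]}R'$ as a lattice over $A\otimes R$. Its reduction is $N\otimes_{k[C]}R'/u^mR'$. Thus $\overline L$ has a filtration with $m$ factors isomorphic to $N(t_0)$.

We claim that $L_K$ is indecomposable. The $m$ embeddings of $K'$ into $\overline K$ over $K$ yield points $t_1,\dots,t_m\in C(\overline K)$. They are distinct, since $K'=K(u)$. We have
$$L\otimes_R\overline K\cong N(t_1)\oplus\dots\oplus N(t_m).$$
The summands are indecomposable by (2.1). They are also pairwise non-isomorphic. Indeed, each pair $(t_i,t_j)$ specializes to $(t_0,t_0)$, so by (b) it does not lie in $\Delta$.

Now let $W$ be a non-zero summand of $L_K$. Then $W\otimes\overline K$ is the direct sum of some of the $N(t_i)$, and it is isomorphic to all its conjugates under $\operatorname{Aut}(\overline K/K)$. This group permutes the points $t_i$ transitively. Hence all the $N(t_i)$ occur, and $W=L_K$.

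Choose $L'$ as in Proposition 1 and let $M=\overline{L'}$. Then $M$ is indecomposable and $M\le\overline L$. In particular, $M$ has dimension vector $m\mathbf d$. By (2.2) and (a),
$$\hom(N(\tau),M)\le\hom(N(\tau),\overline L)\le m\cdot\hom(N(\tau),N(t_0))=mh$$
for almost all $\tau$.

On the other hand, we apply (2.3) over $R'$ to the lattices $N\otimes_{k[C]}R'$ and $L'\otimes_RR'$. Their reductions are $N(t_0)$ and $M$. Their generic fibres become $N(t_1)$ and $\bigoplus_jN(t_j)$ under the first embedding of $K'$ into $\overline K$. Using (1), we obtain
$$\hom(N(t_0),M)\ \ge\ \sum_{j=1}^m\hom(N(t_1),N(t_j))\ \ge\ (h+1)+(m-1)h. \qquad\square$$

Proof of Theorem 1. Proposition 2 attaches an indecomposable module $M$ with dimension vector $m\mathbf d$ to almost every point $t_0$ of $C$. For such a module $M$, there are only finitely many points $\tau$ with $\hom(N(\tau),M)>mh$, and $t_0$ is one of them. So each isomorphism class arises from finitely many points $t_0$ only. Hence we obtain infinitely many isomorphism classes. $\square$

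**Corollary 1.** *Let $K$ be any extension field of $k$. The dimension vector of an indecomposable $A\otimes_kK$-module is a root of $A$.*

Proof. Let $M$ be such a module. By (2.4), $M\otimes\overline K$ is the direct sum of $m$ indecomposable modules with the same dimension vector $\mathbf e$. By (2.1), $\mathbf e$ is a root of $A$. If it is imaginary, then $m\mathbf e$ is a root by Theorem 1.

Otherwise, each of these summands has the form $N\otimes_k\overline K$ for an indecomposable $A$-module $N$. By (2.4), the indecomposable modules $M$ and $N\otimes_kK$ are isomorphic, thus $m=1$. $\square$

## 5. Gradings (Proof of Theorem 2).

Let $A$ be graded by the group $G$, let $X$ be a $G$-set and $X_0$ a finite subset. An *edge* of $X_0$ is a pair $(g,x)$ with $A_g\neq0$ and $x,gx\in X_0$. We think of it as joining $x$ to $gx$. There are only finitely many edges.

A *weight* is an integer-valued function $w$ on the edges such that
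$$w(g'g,x)=w(g',gx)+w(g,x)$$
whenever all three pairs are edges.

Let $M$ be an $X$-graded module with support $X_0$, and let $t\in k^*$. The *twist* $M^t$ has the same underlying graded space, and $a\in A_g$ acts on $M_x$ as $t^{w(g,x)}a$. (If $(g,x)$ is not an edge, then $A_gM_x=0$.) The condition on $w$ says that $M^t$ is again a module. It has the same dimension vector as $M$, by (2.1). It also has the same graded endomorphisms, since the defining equations are only rescaled.

The passage to a fixed point of a torus action is modelled on Weist's localization for stable representations [W]. Proposition 1 takes the place of the projectivity of the moduli spaces used there.

**Proposition 3.** *Let $M$ be $X$-indecomposable with support $X_0$, and let $w$ be a weight. There is an $X$-indecomposable module $M'$, with the same support and dimension vector, which has decompositions $M'_x=\bigoplus_{j\in\mathbb Z}M'_{x,j}$ such that*
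$$A_gM'_{x,j}\subseteq M'_{gx,\,j+w(g,x)}\qquad\text{for all edges }(g,x).$$

Proof. Let $\mathcal V$ be the variety of $X$-graded module structures on the spaces $M_x$ which have the same dimension vector as $M$. Let $\Gamma=\prod_x\operatorname{GL}(M_x)$. The group $\Gamma\times k^*$ acts on $\mathcal V$ by base change and twist. Among the orbits which consist of $X$-indecomposable modules, choose an orbit $\mathcal O$ of smallest dimension. We may assume that $M\in\mathcal O$.

Let $R=k[[s]]$ and form the twist $M^s$ of $M\otimes K$. Its ring of graded endomorphisms is obtained from that of $M$ by scalar extension, so it is local. Thus $M^s$ is indecomposable over the $R$-algebra generated by $A$ and the projections onto the homogeneous components. It contains a lattice for this algebra, namely the $A\otimes R$-module generated by a homogeneous basis.

By Proposition 1, there is an element $\gamma\in\Gamma(K)$ such that $\gamma M^s$ is an $R$-valued point of $\mathcal V$ with $X$-indecomposable reduction. This reduction lies in the closure of $\mathcal O$. The orbits in the boundary of $\mathcal O$ have smaller dimension, so the reduction lies in $\mathcal O$. Thus $\gamma M^s$ is an $R$-valued point of $\mathcal O$.

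Let $S\subseteq\Gamma\times k^*$ be the stabilizer of $M$, as a group scheme. Assume that its projection to $k^*$ is not surjective. Then some character $(\gamma',t)\mapsto t^n$ with $n\ge1$ is trivial on $S$. It defines an invertible regular function on $\mathcal O$. But this function takes the value $s^n$ at our $R$-valued point, and $s^n$ is not a unit. So the projection is surjective.

It follows that $S$ contains a one-parameter subgroup whose projection to $k^*$ is non-trivial. Its weight spaces are decompositions $M_x=\bigoplus_iM_x^{i}$ with
$$A_gM_x^i\subseteq M_{gx}^{\,i+nw(g,x)}$$
for some integer $n\ne0$. The weights in one residue class modulo $n$ give a graded direct summand of $M$. So all weights which occur lie in a single class $i_0+n\mathbb Z$. Put $M'=M$ and $M'_{x,j}=M_x^{\,i_0+nj}$. $\square$

In order to pass from one weight to the whole group, we use a tower argument in the manner of Howie [H].

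Proof of Theorem 2. Let $G$ be locally indicable and $\mathbf d$ a root of $A$. Consider all pairs $(X,M)$, where $X$ is a $G$-set and $M$ is an $X$-indecomposable module with dimension vector $\mathbf d$. There is such a pair in which $X$ is a point. The supports have at most $\dim M$ elements. Choose a pair whose support $X_0$ is as large as possible and, subject to this, has as few edges as possible.

The graph formed by $X_0$ and its edges is connected, since $M$ is $X$-indecomposable. Choose a spanning tree and a vertex $x_0$. For $x\in X_0$, let $c_x\in G$ be the product of the labels $g^{\pm1}$ along the path in this tree from $x_0$ to $x$, so that $c_xx_0=x$. For any edge $(g,x)$, let
$$\eta(g,x)=c_{gx}^{-1}\,g\,c_x .$$
This element fixes $x_0$, and it is trivial for the edges of the spanning tree. Let $H$ be the subgroup generated by the finitely many elements $\eta(g,x)$.

Assume that $H\neq1$. Then there is a surjective homomorphism $\varphi\colon H\to\mathbb Z$. Let $H'$ be its kernel and choose $z\in H$ with $\varphi(z)=1$. The function $w=\varphi\circ\eta$ is a weight. Let $M'$ be as in Proposition 3.

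We give $M'_{x,j}$ the degree $c_xz^jH'$ in the $G$-set $X'=G/H'$. For an edge $(g,x)$, we have
$$g\,c_xz^jH'=c_{gx}\,z^{\,j+w(g,x)}H',$$
so this is an $X'$-grading. It refines the $X$-grading along the map $X'\to X$, $cH'\mapsto cx_0$. Hence $M'$ is $X'$-indecomposable.

By the maximality of $X_0$, each space $M'_x$ is concentrated in a single degree $j(x)$. The edges of the new support then correspond to those edges $(g,x)$ of $X_0$ which satisfy
$$w(g,x)=j(gx)-j(x).$$
By the minimality of the number of edges, this equation holds for all edges. The edges of the spanning tree show that $j$ is constant. But then $w=0$, and therefore $\varphi=0$, a contradiction.

Thus $H=1$, that is, $gc_x=c_{gx}$ for all edges. Giving $M_x$ the degree $c_x$, we obtain a $G$-grading for which $M$ is $G$-indecomposable. Locally indicable groups are torsion-free, so $M$ is indecomposable by Lemma 1. $\square$

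Theorems 1 and 2 together give:

**Corollary 2.** *Let $A$ be graded by a locally indicable group, and let $\mathbf d$ be an imaginary root. For every $m\ge1$, there is a gradable indecomposable module with dimension vector $m\mathbf d$.* $\square$

## 6. Families of algebras (Proof of Theorem 3 and Theorem 4).

Proof of Theorem 3. The numbers $p(A_i,d)$ do not change when the algebraically closed base fields are enlarged. So we may extend $R$ and assume that it is complete with algebraically closed residue field.

Assume that $p=p(A_1,d)$ is not $-\infty$. Choose $c$ such that the set $I_c\subseteq\operatorname{mod}(A_1,d)$ has dimension $c+p$. Choose an irreducible component of its closure which has this dimension. After a finite extension of $K$, the component is defined over $K$.

Let $Y$ be its closure in the $R$-scheme of $\Lambda$-module structures of rank $d$. Then $Y$ is integral, flat over $R$ and stable under $\operatorname{GL}_d$. Its generic point is an absolutely indecomposable module. By semicontinuity, all orbits in the geometric fibres of $Y$ have dimension at most $c$.

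The special fibre $Y_0$ is not empty. Indeed, a closed point of the generic fibre is a module over a finite extension of $K$, and by (2.3) it contains a lattice. Let $D$ be an irreducible component of $Y_0$. By flatness, $\dim D=c+p$. We claim that the generic point of $D$ is absolutely indecomposable.

Choose a discrete valuation ring in the function field of $Y$ which dominates the local ring of $Y$ at the generic point of $D$. Extend it to a complete discrete valuation ring $R'$ with algebraically closed residue field $k'$. The resulting $R'$-valued point of $Y$ is a lattice $L$. Its generic fibre is indecomposable, and $\overline L$ is a geometric generic point of $D$.

Choose $L'$ as in Proposition 1. Since $Y$ is closed and stable under $\operatorname{GL}_d$, also $L'$ defines an $R'$-valued point of $Y$. Thus $\overline{L'}\in Y_0(k')$.

The orbit closure of $\overline{L'}$ lies in some component of $Y_0\otimes k'$, and it contains $\overline L$. The point $\overline L$ lies on no component other than $D\otimes k'$. Hence $\overline{L'}\in D(k')$. But $\overline L$ has the largest orbit dimension which occurs in $D$, so it cannot lie in the boundary of the orbit of $\overline{L'}$. Thus $\overline L\cong\overline{L'}$, and this proves the claim.

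It follows that a dense open subset of $D$ consists of indecomposable modules with a fixed orbit dimension $c'\le c$. Therefore
$$p(A_0,d)\ge (c+p)-c'\ge p. \qquad\square$$

For Theorem 4, we first need a representation over $\mathbb Q$. We use the deformed preprojective algebras $\Pi^\lambda$ of $Q$ and the following known results.

(i) Over an algebraically closed field, a representation of $Q$ extends to a $\Pi^\lambda$-module if and only if $\lambda$ vanishes on the dimension vectors of all its direct summands [C4, Theorem 3.3].

(ii) If $\lambda$ does not vanish on the simple root $e_i$, there is a reflection functor from $\Pi^\lambda$-modules to $\Pi^{\lambda\circ s_i}$-modules, which acts on dimension vectors by the simple reflection $s_i$ [CH, Theorem 5.1]. It is defined over $\mathbb Q$ if $\lambda$ is rational.

(iii) If $\beta$ is a simple root or an indivisible vector in the fundamental region, then the general representation with dimension vector $\beta$ is indecomposable [K1, K2].

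**Lemma 3.** *There is an absolutely indecomposable representation of $Q$ over $\mathbb Q$ with dimension vector $\alpha$.*

Proof. The root $\alpha$ arises from a root $\beta$ as in (iii) by a sequence of simple reflections, each of which increases the height. Let $\omega$ be their product, so that $\alpha=\omega\beta$.

Choose a rational linear form $\lambda$ with $\lambda(\beta)=0$, which is non-zero on the following finitely many vectors. These are the pull-backs of the simple roots at which we reflect, and the vectors $\omega^{-1}\gamma$ with $0<\gamma<\alpha$. Such a form exists, since none of these vectors is proportional to $\beta$.

Rational points are dense in the space of representations. So by (iii), there is an absolutely indecomposable representation over $\mathbb Q$ with dimension vector $\beta$. By (i), it extends to a $\Pi^\lambda$-module. It does so over $\mathbb Q$, since this amounts to solving linear equations.

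By (ii), we obtain a rational $\Pi^{\lambda\circ\omega^{-1}}$-module with dimension vector $\alpha$. Its restriction to $Q$ is absolutely indecomposable, by (i) and the choice of $\lambda$. $\square$

Proof of Theorem 4. Let $M$ be as in Lemma 3. The path ring $\mathbb ZQ$ is a finitely generated abelian group, so $M$ contains a $\mathbb ZQ$-lattice $L$.

The points of $\operatorname{Spec}\mathbb Z$ at which the geometric fibre of $L$ is decomposable form a constructible set. It does not contain the generic point, so it consists of finitely many primes.

Let $\ell$ be one of them. The representation $M\otimes\mathbb Q_\ell$ is indecomposable. By Proposition 1, it contains a lattice with indecomposable reduction. We change $L$ at the prime $\ell$ accordingly, without changing it at any other prime.

After finitely many such steps, $L/\ell L$ is indecomposable for every prime $\ell$. Since $\alpha$ is indivisible, (2.4) shows that $L/\ell L$ is absolutely indecomposable. Thus $L$ is absolutely indecomposable over every prime field, and hence indecomposable over every field. $\square$

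## 7. Examples.

The following examples show that the change of lattice cannot be omitted. We consider the Kronecker algebra with two arrows. Let $J_r(t)$ be the Jordan block of size $r$ with eigenvalue $t$, and let $B_r(t)$ be the indecomposable Kronecker module given by the pair $(1,J_r(t))$.

**I. Multiples.** Let $k$ have characteristic $0$. In section 4, take $N(t)=B_2(t)$ and $m\ge2$. For the lattice $L$ used there, the second arrow acts on $\overline L$ as $J_2(t_0)\otimes1+1\otimes J_m(0)$. Thus
$$\overline L\cong B_{m+1}(t_0)\oplus B_{m-1}(t_0).$$
So the obvious iterated self-extension of $N(t_0)$ decomposes, for every $t_0$. The module $M$ of Proposition 2 is $B_{2m}(t_0)$.

**II. Graded limits.** Give the first arrow the degree $0$ and the second the degree $1$. The module $B_2(1)$ is not gradable. Its twist is the pair $(1,sJ_2(1))$, with decomposable reduction $B_1(0)\oplus B_1(0)$. Rescaling one basis vector at each vertex turns the twist into $(1,J_2(s))$. The new reduction $B_2(0)$ is gradable and indecomposable.

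## 8. A warning, some remarks and questions.

**Warning.** Theorem 2 fails for groups with torsion. Let $k$ have characteristic $\ell$, let $G$ be cyclic of order $\ell$, and grade $A=kG$ by $G$. The gradable modules are free, whereas there are indecomposable modules in all dimensions from $1$ to $\ell$.

**Remark 1.** Theorem 3 contains the main step of Gabriel's theorem [G1] that finite representation type is open. If $A_0$ is representation-finite, then $p(A_1,d)\le0$ for all $d$, and $p(A_1,d)=-\infty$ for large $d$. Thus $A_1$ is representation-finite. This argument uses neither of the Brauer-Thrall conjectures, and it shows in which dimensions the indecomposable $A_1$-modules can occur.

**Remark 2.** By the second Brauer-Thrall conjecture, now a theorem (see [Ba] and the account in [Bo]), every representation-infinite algebra has an imaginary root. Theorem 1 then yields the numerical statement of [Bo] quoted in the introduction. It does not yield the representation embeddings constructed there.

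**Question 1.** Is $p(A,md)\ge p(A,d)$ for all $m\ge1$? Theorem 1 shows that $p(A,md)\ge1$ whenever $p(A,d)\ge1$. Our method recovers $t_0$ from $M$ only because the family is parametrized by a curve.

**Question 2.** Does Theorem 2 hold for all torsion-free groups?

**Question 3.** Does Theorem 4 hold for divisible roots? The proof uses indivisibility in Lemma 3, and again in order to pass from indecomposable reductions to absolutely indecomposable ones.

## 9. References.

[Ba] R. Bautista: On algebras of strongly unbounded representation type. Comment. Math. Helv. 60 (1985), 392–399.

[Be] J. Bellaïche: À propos d'un lemme de Ribet. Rend. Sem. Mat. Univ. Padova 109 (2003), 45–62.

[Bo] K. Bongartz: Representation embeddings and the second Brauer-Thrall conjecture. arXiv:1611.02017.

[C1] W. Crawley-Boevey: On tame algebras and bocses. Proc. London Math. Soc. 56 (1988), 451–483.

[C2] W. Crawley-Boevey: Tameness of biserial algebras. Arch. Math. 65 (1995), 399–407.

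[C3] W. Crawley-Boevey: Rigid integral representations of quivers. In: Representation Theory of Algebras. CMS Conf. Proc. 18 (1996), 155–163.

[C4] W. Crawley-Boevey: Geometry of the moment map for representations of quivers. Compositio Math. 126 (2001), 257–293.

[CH] W. Crawley-Boevey, M. P. Holland: Noncommutative deformations of Kleinian singularities. Duke Math. J. 92 (1998), 605–635.

[DS] P. Dowbor, A. Skowroński: Galois coverings of representation-infinite algebras. Comment. Math. Helv. 62 (1987), 311–337.

[FW] H. Franzen, T. Weist: The value of the Kac polynomial at one. Quart. J. Math. 69 (2018), 13–32.

[G1] P. Gabriel: Finite representation type is open. In: Representations of Algebras. Lecture Notes in Math. 488 (1975), 132–155.

[G2] P. Gabriel: The universal cover of a representation-finite algebra. In: Representations of Algebras. Lecture Notes in Math. 903 (1981), 68–105.

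[Ge] Ch. Geiss: On degenerations of tame and wild algebras. Arch. Math. 64 (1995), 11–16.

[GG] R. Gordon, E. L. Green: Graded Artin algebras; Representation theory of graded Artin algebras. J. Algebra 76 (1982), 111–137 and 138–152.

[H] J. Howie: On pairs of 2-complexes and systems of equations over groups. J. Reine Angew. Math. 324 (1981), 165–174.

[K1] V. G. Kac: Infinite root systems, representations of graphs and invariant theory. Invent. Math. 56 (1980), 57–92.

[K2] V. G. Kac: Root systems, representations of quivers and invariant theory. In: Invariant Theory. Lecture Notes in Math. 996 (1983), 74–108.

[Ri] K. A. Ribet: A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$. Invent. Math. 34 (1976), 151–162.

[R1] C. M. Ringel: Indecomposable representations of the Kronecker quivers. arXiv:1009.5635.

[R2] C. M. Ringel: The shift orbits of the graded Kronecker modules. arXiv:1709.02552.

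[S] S. O. Smalø: The inductive step of the second Brauer-Thrall conjecture. Canad. J. Math. 32 (1980), 342–349.

[T] J. G. Thompson: Vertices and sources. J. Algebra 6 (1967), 1–6.

[W] T. Weist: Localization in quiver moduli spaces. arXiv:0903.5442.
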